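\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\R{{\mathbb R}}
\newcommand\bS{{\mathbb S}}
\newcommand\bE{{\mathbb E}}
\newcommand\bB{{\mathbf B}}
\newcommand\bA{{\mathbf A}}
\newcommand\bC{{\mathbf C}}
\newcommand\bp{{\mathbf p}}
\newcommand\bn{{\mathbf n}}
\newcommand\be{{\mathbf e}}
\newcommand\cN{{\mathcal N}}
\newcommand\cT{{\mathcal T}}
\newcommand\cD{{\mathcal D}}
\newcommand\spt{\operatorname{spt}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\Dir{\operatorname{Dir}}
\newcommand\Jac{\operatorname{Jac}}
\newcommand\eps{\varepsilon}
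\newcommand\res{\mathbin{\llcorner}}
\newcommand\step[1]{\medskip\noindent\textsc{#1}}

\title[Tangent cones in dimension three]{Tangent cones to $3$-dimensional almost minimizing currents are unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $3$-dimensional almost area minimizing integer rectifiable current, of any codimension, has a unique tangent cone at every interior point. Nothing is assumed about the multiplicity or the singularities of the cone. The proof rests on a gradient inequality which holds near every $3$-dimensional area minimizing cone. This inequality also gives uniqueness of tangent cones at infinity, and shows that the densities of such cones form a discrete set.
\end{abstract}

\maketitle

We study $3$-dimensional integer rectifiable currents in $\R^{n+3}$ which minimize the area, exactly or up to a small error. We use the notation of \cite{Sim} and the following notion from \cite{DSS}.

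\begin{definition}
An $m$-dimensional integer rectifiable current $T$ in $\R^{m+n}$ is \emph{almost minimizing} if each $x_0\notin\spt\partial T$ admits $C_0,r_0,\alpha_0>0$ such that
\[
\|T\|(\bB_r(x_0))\le\|T+\partial S\|(\bB_r(x_0))+C_0r^{m+\alpha_0}
\]
whenever $r<r_0$ and $S$ is an integral current supported in $\bB_r(x_0)$.
\end{definition}

Let $T_{x_0,r}$ be the image of $T$ under $x\mapsto(x-x_0)/r$. Its subsequential limits as $r\downarrow0$ are area minimizing cones. Whether they depend on the subsequence is an old problem \cite[Problem 5.2]{Open}. For $m=2$ it was solved by White \cite{Wh} for minimizers, and by De Lellis, Spadaro and Spolaor \cite{DSS} for almost minimizers. We solve it for $m=3$.

\begin{theorem}\label{t:main}
Let $T$ be a $3$-dimensional almost minimizing current in $\R^{n+3}$ and let $x_0\in\spt T\setminus\spt\partial T$. Then $T_{x_0,r}$ converges to an area minimizing cone as $r\downarrow0$.
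\end{theorem}

The following currents are almost minimizing by \cite[Proposition 0.4]{DSS}.

\begin{corollary}
A $3$-dimensional integral current has a unique tangent cone at every interior point if it is
\begin{itemize}
\item[(a)] area minimizing in a $C^2$ submanifold of a euclidean space, or
\item[(b)] semicalibrated by a $C^1$ form, or
\item[(c)] the spherical cross section of a $4$-dimensional area minimizing cone.
\end{itemize}
\end{corollary}

The same method gives two global statements.

\begin{theorem}\label{t:global}
\begin{itemize}
\item[(a)] An area minimizing $3$-dimensional current $T$ in $\R^{n+3}$ with $\partial T=0$ and $\sup_rr^{-3}\|T\|(\bB_r)<\infty$ has a unique tangent cone at infinity.
\item[(b)] The densities of the $3$-dimensional area minimizing cones in $\R^{n+3}$ take finitely many values below any given bound.
\end{itemize}
\end{theorem}

In dimension $m\ge3$, Allard and Almgren \cite{AA} and Simon \cite{Si1} proved uniqueness for cones of multiplicity one with a smooth link. Certain cylindrical cones of multiplicity one were treated by Simon \cite{Si2} and Sz\'ekelyhidi \cite{Sz}. Recently Li \cite{Li} treated special Lagrangian cones in $\mathbb C^3$ whose links are immersed with transverse double points. For general minimizers, De Lellis, Minter and Skorobogatova \cite{DMS} and Krummel and Wickramasekera \cite{KW} proved uniqueness outside an $\mathcal H^{m-2}$-null set. Theorem \ref{t:main} has no exceptional set, and the link may have branch points, self-intersections and components of any multiplicity. As far as we know, it is new for $3$-dimensional minimizers even if all tangent cones are assumed to be multiple planes, a case raised by Almgren \cite[Section I.11(2)]{Alm}.

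As in \cite{Si1}, uniqueness follows from a gradient inequality (Section \ref{s:gradient}). Its proof has two parts. In Sections \ref{s:tech}--\ref{s:surface} we approximate a spherical slice of a nearly conical minimizer by an almost harmonic map of \emph{bounded genus}. This uses the regularity of $2$-dimensional minimizers and of links \cite{Ch,DSS3}, Stuvard's multiple valued Jacobi fields \cite{St}, and a simplified form of Almgren's center manifold. In Section \ref{s:maps} we prove a gradient inequality for such maps. Inequalities of this type near simple bubble trees are due to Malchiodi, Rupflin and Sharp \cite{MRS} and Rupflin \cite{Ru}. We reach arbitrary degenerations by combining the loop group method of \cite{DPW} with Kurdyka's argument \cite{Ku}. The idea of treating $\lambda\log\lambda$ as an independent variable on a neck appears in Traizet's work \cite{Tr}.

\section{A gradient inequality and the proof of Theorems \ref{t:main} and \ref{t:global}}\label{s:gradient}

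Let $x^\perp$ be the component of $x$ normal to the current, let $\bS=\partial\bB_1$, and let $\bA=\bB_4\setminus\overline\bB_{1/4}$. A current is area minimizing in an open set if adding a compactly supported integral cycle does not lower its mass. Let $\log_N$ be the $N$-fold iterated logarithm. For small $v>0$ put
\[
\varphi_N(v)=\frac1{\log_N\frac1v},\qquad
\psi_N(v)=\frac1{\varphi_N'(v)}=v\,\log_1\tfrac1v\cdots\log_{N-1}\tfrac1v\,\big(\log_N\tfrac1v\big)^2,
\]
and put $\psi_N(0)=0$. Note that $\psi_{N+1}=o(\psi_N)$. We prove Theorem \ref{t:main} in the following more precise form.

\begin{theorem}\label{t:rate}
Let $T$ be as in Theorem \ref{t:main}, with $x_0=0$. There is $N$ such that, for all small $r$,
\begin{equation}\label{e:rate}
\int_{\bB_r}\frac{|x^\perp|}{|x|^4}\,d\|T\|\le\frac1{\log_N(1/r)} .
\end{equation}
The tangent cone is unique, and for a.e.\ small $r$ the flat distance from its link to $\partial(T_{0,r}\res\bB_1)$ obeys the same bound.
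\end{theorem}

Sections \ref{s:red}--\ref{s:maps} prove the inequality on which this rests.

\begin{theorem}[Gradient inequality]\label{t:grad}
Let $T_j$ be $3$-dimensional area minimizing currents without boundary in $\bA$, with locally bounded masses, which converge to an area minimizing cone $\bC$ of $\R^{n+3}$. Put $v_j=\big|\|T_j\|(\bB_2\setminus\bB_1)-\|\bC\|(\bB_2\setminus\bB_1)\big|$. Then there is $N$ such that
\[
\psi_N(v_j)^2\le\int_{\bA}|x^\perp|^2\,d\|T_j\|\qquad\text{for all large }j .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:rate}]
Write $\theta_T(r)=r^{-3}\|T\|(\bB_r)$. The proof of the almost monotonicity formula \cite[Proposition 2.1]{DSS} uses only comparison with cones. It shows that if $T'$ minimizes mass in $\bB_8$ up to an additive error $\eps$, then
\begin{equation}\label{e:mon}
c\int_{\bB_t\setminus\bB_s}|x^\perp|^2\,d\|T'\|\le\theta_{T'}(t)-\theta_{T'}(s)+C\eps,\qquad\tfrac18\le s<t\le8 .
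\end{equation}
It also shows that, for large $K$, the function $v(r)=\theta_T(r)-\theta_T(0)+Kr^{\alpha_0}$ is increasing, and that
\[
\Delta(r):=v(8r)-v(r/8)\ge c\,r^{\alpha_0}+c\int_{\bB_8\setminus\bB_{1/8}}|x^\perp|^2\,d\|T_{0,r}\| .
\]

\step{Step 1.} We claim that $\Delta(r)\ge\psi_N(v(r))^2$ for some $N$ and all small $r$. Otherwise there are $r_j\downarrow0$ with $\Delta(r_j)=o(\psi_N(v(r_j))^2)$ for every $N$. We may assume that $T_{0,r_j}$ converges to a minimizing cone $\bC$.

Let $T_j$ have least mass in $\bB_8$ among the currents which differ from $T_{0,r_j}$ by a cycle supported in $\overline\bA$. It minimizes in $\bB_8$ up to $Cr_j^{\alpha_0}$. Its mass ratios at the radii $\frac18$ and $8$ are those of $T_{0,r_j}$, up to the same error. Hence \eqref{e:mon} gives
\[
\int_{\bB_8\setminus\bB_{1/8}}|x^\perp|^2d\|T_j\|\le C\Delta(r_j),\qquad
\|T_j\|(\bB_2\setminus\bB_1)=7\theta_T(0)+7v(r_j)+O(\Delta(r_j)).
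\]
Any limit of $T_j$ is therefore conical in $\bB_8\setminus\bB_{1/8}$, and so equals $\bC$. Since $\Delta(r_j)=o(v(r_j))$, this contradicts Theorem \ref{t:grad}.

\step{Step 2.} Put $v_i=v(8^{-i})$ and $\Delta_i=v_{i-1}-v_{i+1}$. If $v_{i-1}\le2v_{i+1}$, then
\[
\sqrt{\Delta_i}\le\Delta_i/\psi_N(v_i)\le2\big(\varphi_N(v_{i-1})-\varphi_N(v_{i+1})\big).
\]
Otherwise $\sqrt{\Delta_i}\le4(\sqrt{v_{i-1}}-\sqrt{v_{i+1}})$. Thus $\sum_{l>i}\sqrt{\Delta_l}\le C\varphi_N(v_i)$. Also $\Delta_i\ge v_i^2$, so $v_i\le C/i$. The Cauchy--Schwarz inequality on each annulus now gives \eqref{e:rate}, with a larger $N$.

The integral in \eqref{e:rate} bounds the mass of the radial projection of $T\res(\bB_r\setminus\bB_s)$ to $\bS$. The boundary of that projection is $\partial(T_{0,r}\res\bB_1)-\partial(T_{0,s}\res\bB_1)$. So these slices converge in the flat norm, and their limit is the link of every tangent cone.
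\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
For (a), repeat the argument with $v(r)=\theta_T(\infty)-\theta_T(r)$ and $r\uparrow\infty$, applying Theorem \ref{t:grad} directly to $T_{0,r_j}$. For (b), cones of bounded density form a compact set. Along a convergent sequence of cones, Theorem \ref{t:grad} gives $v_j=0$ for large $j$.
\end{proof}

\section{Reduction of Theorem \ref{t:grad} to two propositions}\label{s:red}

Suppose that Theorem \ref{t:grad} fails. Along a subsequence we then have $v_j>0$, and there are $\eta_j>0$ with
\begin{equation}\label{e:contra}
\int_{\bA}|x^\perp|^2\,d\|T_j\|\le\eta_j^2,\qquad \eta_j/\psi_N(v_j)\to0\quad\text{for every }N .
\end{equation}

\subsection{Conventions}
To avoid repeated extraction of subsequences, we fix a nonprincipal ultrafilter on $\mathbb N$. All objects (currents, points, radii, sets) depend on $j$, which we suppress, unless they are called \emph{constant} or \emph{fixed}. Limits are taken along the ultrafilter, and an assertion holds if the set of $j$ for which it holds belongs to the ultrafilter. We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$ for a constant $C$. We write $a\sim b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if $a/b\to0$. For positive $a,b$, exactly one of $a\lesssim b$ and $a\gg b$ holds.

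We often use the \emph{diagonal principle}: if $E_1\supset E_2\supset\cdots$ are nonempty, some element lies in all of them. Indeed, at step $j$ one picks a point of the last nonempty $E_m$ with $m\le j$. For conditions which can be checked for each $j$ separately, this has two consequences.
\begin{itemize}
\item If each element of a set satisfies an estimate with some constant, then one constant serves for all elements.
\item If a condition holds whenever certain parameters are $\ll1$, then it holds whenever they are below a small constant.
\end{itemize}

\subsection{A good slice}
For $0$-homogeneous $\phi$ define $\nu_t(\phi)=t^{-2}\int\phi\,\frac{|x-x^\perp|}{|x|}\,d\|\langle T,|\cdot|,t\rangle\|$. Testing stationarity with $\psi(|x|)\phi(x)x/|x|^3$ gives, for a.e.\ $s<t$,
\begin{equation}\label{e:flux}
\nu_t(\phi)-\nu_s(\phi)=\int_{\bB_t\setminus\bB_s}\Big(3\phi\frac{|x^\perp|^2}{|x|^5}-\frac{\nabla\phi\cdot x^\perp}{|x|^3}\Big)d\|T\| .
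\end{equation}
We dilate $T$ by a factor in $[\frac12,1]$ and multiply $\eta$ by a constant. By the maximal inequality, this can be done so that
\begin{equation}\label{e:noise}
\int_{\{||x|-1|<r\}}|x^\perp|^2\,d\|T\|\le\eta^2r\qquad\text{for }0<r\le\tfrac12 .
\end{equation}
Then $\nu=\lim_{t\to1}\nu_t$ exists and is a measure on $Z:=\bS\cap\spt T$. By \eqref{e:flux} and the coarea formula,
\begin{equation}\label{e:nu}
\nu(\bB_r(y))\lesssim r^2\quad(r\ge\eta),\qquad|\nu(\bS)-\lim\nu(\bS)|=\tfrac37v+O(\eta^2).
\end{equation}

\subsection{Almost critical maps}
A \emph{plumbing family} consists of a fixed compact oriented surface $\Sigma_0$, whose boundary circles are grouped in pairs $e$, and of metrics on $\Sigma_0$ depending analytically on a finite-dimensional parameter $b$. The metrics have the same area form. Near the boundary they are cylindrical and independent of $b$. The closed surface $\Sigma_{b,\lambda}$ is obtained by joining each pair of circles by the \emph{neck}
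\[
\{z_1z_2=\lambda_e,\ |z_1|,|z_2|\le1\},\qquad\lambda_e\in\mathbb C\setminus\{0\},
\]
which has metric $|dz_1/z_1|^2$ and length $L_e=\log(1/|\lambda_e|)$.

We use the standard description of a neighborhood of a nodal curve in the Deligne--Mumford space \cite[Section 2]{Wo}, \cite{HK}, after adding marked points for stability. If closed Riemann surfaces converge to a nodal curve, then they are biholomorphic to members of one plumbing family with $b,\lambda\to0$, by maps which converge away from the nodes.

\begin{definition}
Let $u:\Sigma_{b,\lambda}\to\bS$ be smooth, with $b,\lambda\to0$. Put $E(u)=\frac12\int|du|^2$ and $\cT=\Delta u+|du|^2u$. We call $u$ \emph{$\eta$-critical} if the following hold for a constant $c>0$.
\begin{itemize}
\item[(C1)] $L_e\lesssim\log(1/\eta)$.
\item[(C2)] For each $l\ge1$, $|\nabla^lu|\lesssim1$ on $\Sigma_0$ and $|\nabla^lu|\lesssim(|z_1|+|z_2|)^c$ on the necks.
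\item[(C3)] $|\cT|+|\nabla\cT|\lesssim\eta$, and the Hopf differential of $u$ is $O(\eta^2)$.
\item[(C4)] $|\int\cT\cdot Y(u)|\lesssim\eta\|Y\|_{C^{1/2}}$ for all $Y:\bS\to\R^{n+3}$.
\end{itemize}
\end{definition}

\begin{proposition}\label{p:surface}
There are an $\eta$-critical map $u$ and a constant $m\ge1$ with $E(u)=m\,\nu(\bS)+O(\eta^{3/2})$.
\end{proposition}

\begin{proposition}\label{p:maps}
If $u$ is $\eta$-critical, there are a constant $N$ and numbers $V=E(u)+O(\eta^{3/2})$ with $\psi_N(|V-\lim V|)\lesssim\eta$.
\end{proposition}

By \eqref{e:contra} we have $\eta^{3/2}\ll v$. So \eqref{e:nu} and the two propositions give $\psi_N(v)\lesssim\eta$. This contradicts \eqref{e:contra} and proves Theorem \ref{t:grad}.

\section{Four technical lemmas}\label{s:tech}

\subsection{Blow-up off a submanifold}
Let $\cN$ be oriented immersed $3$-dimensional submanifolds which converge locally smoothly, with second fundamental form $A$ and mean curvature $H$. We give a neighborhood of the zero section of the normal bundle the metric pulled back from $\R^{n+3}$. Its projection is $\bp$ and its fiber coordinate is $\bn$. For a $k$-valued normal field $f$ (see \cite{DS1}), $\mathbf G_f$ is its graph, $\mathring f$ is $f$ minus its average, and
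\[
\Jac(f)=\int\sum_i|\nabla^\perp f_i|^2-|A\cdot f_i|^2 .
\]

\begin{lemma}\label{l:blow}
Let $\delta\ll1$ and $|H|\lesssim\delta$. Let $U$ be an area minimizing cycle in this neighborhood, with locally bounded mass, $\bp_\sharp U=k\llbracket\cN\rrbracket$ and $|\bn|\lesssim\delta$ on $\spt U$. There is $\gamma(k,n)>0$ such that, over each compact subdomain, the following hold.
\begin{itemize}
\item[(a)] $\int|\vec U-\vec\cN|^2d\|U\|\lesssim\delta^2$.
\item[(b)] There is a $k$-valued $f$ with $|f|\lesssim\delta$, $\Lip f\lesssim\delta^\gamma$ and $\mathbf M(U-\mathbf G_f)\lesssim\delta^{2+\gamma}$. Up to $O(\delta^{2+\gamma})$, $\mathring f$ minimizes $\Jac$ among average-free fields with the same boundary values and the same type of bounds.
\item[(c)] $f/\delta$ converges in $L^2$ to a field $w$ which obeys uniform H\"older estimates. The field $\mathring w$ minimizes $\Jac$, and so does $w$ if $H=0$. The support of $U$, dilated by $1/\delta$ in the fibers, converges to the graph of $w$ in the Hausdorff sense.
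\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $\be(\Omega)=\frac12\int_{\bp^{-1}\Omega}|\vec U-\vec\cN|^2d\|U\|$. Since $\langle\vec U,\vec\cN\rangle=\det(I-A\cdot\bn)\,\bp^*{\rm vol}(\vec U)$,
\begin{equation}\label{e:mass}
\|U\|(\bp^{-1}\Omega)=k|\Omega|+\be(\Omega)-(U\res\bp^{-1}\Omega)\Big(\big(H\cdot\bn+\tfrac12|A\cdot\bn|^2+O(\delta^3)\big)\bp^*{\rm vol}\Big).
\end{equation}
Let $D_s\subset D_t$ be concentric balls of $\cN$. Compare $U$ with its image under $\bn\mapsto\chi\bn$, where $\chi=0$ on $D_s$ and $\chi=1$ outside $D_t$. By \eqref{e:mass},
\[
\be(D_s)\le C\be(D_t\setminus D_s)+C\delta^2t^3(t-s)^{-2}\qquad(t\ge\delta).
\]
For $t-s<\delta$ this is just the mass bound. Filling the hole and iterating gives $\be(D_s)\lesssim\delta^2s$ for all $s\ge\delta$.

(b) Let $s=\delta^{1-\eps}$, with $\eps$ a small constant. In a cylinder of radius $s$ over a tangent plane of $\cN$, the euclidean excess of $U$ is $E\lesssim s^{-3}\be(D_{2s})+s^2$, and $s^{-3}\be(D_{2s})\lesssim\delta^{2\eps}$. By Almgren's approximation theorem \cite[Theorem 2.4]{DS2}, in a smaller cylinder $U$ is a graph of slope $CE^{\gamma_1}$ outside a set of mass $CE^{1+\gamma_1}s^3$. Summed over a cover, these masses are $O(\delta^{2+2\eps\gamma_1}+s^{2+2\gamma_1})$. Hence, for small $\eps$ and $\gamma$,
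\[
\be\le C\delta^{2\gamma}\mathcal H^3+\be',\qquad\text{where $\be'$ has mass }O(\delta^{2+3\gamma}).
\]
The maximal function of $\be$ is thus $O(\delta^{2\gamma})$ outside a set over which $U$ has mass $O(\delta^{2+\gamma})$. On the good set the slices of $U$ form a $k$-valued function with Lipschitz constant $O(\delta^\gamma)$, by \cite[Proposition 3.2]{DS2} in local trivializations. Let $f$ be an extension of it.

Put $\mathcal J(f)=\Jac(f)-2\int\sum_iH\cdot f_i$. Let $f'$ have the same boundary values, with $|f'|\lesssim\delta$ and $\Lip f'\le\Lambda$, where $\delta^\gamma\le\Lambda\ll1$. Comparing $U$ with $U-\mathbf G_f+\mathbf G_{f'}$ and using \eqref{e:mass}, we get
\begin{equation}\label{e:almost}
\mathcal J(f)\le\mathcal J(f')+C\Lambda^2\Dir(f')+C\delta^{2+\gamma}.
\end{equation}
Since $\mathcal J(f)$ is $\Jac(\mathring f)$ plus a functional of the average, (b) follows.

(c) Inequality \eqref{e:almost} extends, with $o(1)$ in place of $C\Lambda^2$, to compactly supported $W^{1,2}$ modifications $f'$ with $|f'|^2+\Dir(f')\lesssim\delta^2$. Indeed, the sum of $\Lambda^2|\{M|Df'|>\Lambda\}|$ over dyadic $\Lambda$ is at most $C\Dir(f')$, where $M$ is the maximal function. So for some $\Lambda\in[\delta^{\gamma/2},\delta^{\gamma/4}]$ the Lipschitz truncation at level $\Lambda$ raises the energy by at most $C\Dir(f')/|\log\delta|$. The usual interpolation in a thin collar \cite[Proposition 3.20]{DS1} then shows that $w$ minimizes the limit of $\delta^{-2}\mathcal J(\delta\,\cdot)$. This gives the assertions on minimality.

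Let $\delta^{2/3}\le s\le c$ and $e(s)=\be(D_s)/(s\delta^2)$. Apply the above at scale $s$, with $\delta/s$ in place of $\delta$. Compare with $\Dir$-minimizers on concentric balls $D_t$. Their energy is at most $t/(1+c)$ times the energy of their trace \cite[Proposition 3.10]{DS1}. Integrating in $t$ gives
\[
e(s/2)\le(1-c)e(s)+o(1)e(2s)+Cs^{\gamma/2}.
\]
So $e(s)\lesssim s^{2\alpha}$ for some $\alpha>0$, and $w$ is $\alpha$-H\"older. By the Poincar\'e inequality, the means of the approximations at scales $s$ and $s/2$ differ by $O(\delta s^\alpha)$.

At the scale $s=\delta^{2/3}$ around $x$, $\cN$ is within $O(s^2)=o(\delta)$ of its tangent plane. Hence the root mean square distance of $U$ from the planes $x+\delta w_i(x)+T_x\cN$ is $o(\delta)$. For a union of parallel planes, this distance controls the maximal distance in a smaller cylinder \cite[Theorem 3.2]{DMS}. This proves (c).
\end{proof}

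\subsection{Clusters}
Write $\Theta(y,r)=\|T\|(\bB_r(y))/(\omega_3r^3)$. Fix an integer $Q$ with $\Theta(y,\frac14)\le Q$ on $\bS$. For $y\in Z$ put
\[
d_k(y)=\max\big\{\eta,\ \sup\{r\le\tfrac14:\Theta(y,r)\le k-\tfrac12\}\big\}.
\]
This is the distance at which $k$ layers of $T$ are seen from $y$. Note that $d_1=\eta$ and $d_{Q+1}=\frac14$.

Let $y\in\bS$ and $\eta\ll r\ll1$. By \eqref{e:noise}, $T_{y,r}$ converges to $\R\times T_\infty$, where $T_\infty$ is a $2$-dimensional minimizer in $\bE=\R^{n+2}$. At scales $r\sim1$ we do not rescale: we put $\bE=\bS$ and let $T_\infty$ be the link of $\bC$. In both cases the following is known.
\begin{itemize}
\item The singular points of $T_\infty$ are isolated \cite{Ch,DSS3}.
\item Its tangent cones, at points and at infinity, are sums of planes meeting only at the origin \cite{Mo}. In particular its densities are integers.
\item Its support approaches these cones at a power rate: see \cite[Theorem 3.1]{DSS} and, at infinity, \cite{Ri} and \cite[Theorem 2.13]{EFM}.
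\end{itemize}

A \emph{piece} of $T$ in an open set is its restriction to a relatively open and closed part of the support. A \emph{component} is a connected piece. Pieces are minimizing cycles and satisfy \eqref{e:flux} locally. Hence the restriction of $\nu$ to a piece converges, after rescaling, to the mass of the cross section of its limit. In particular each point of this cross section is a limit of points of $Z$ in the piece.

Let $M$ be a connected oriented minimal surface immersed in $\bE$. Let $\hat M$ be $\R\times M$ or, if $\bE=\bS$, the cone over $M$ in $\{\frac12<|x|<\frac32\}$. A \emph{cluster of degree $k$} over $M$ is a cycle $U$ in the normal bundle of $\hat M$, defined over each compact set, which converges to $k\llbracket\hat M\rrbracket$ and which the normal exponential map identifies with a relatively open part of the rescaled $T$. A cluster is minimizing, because competitors can be pushed forward.

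A \emph{sheet} is a minimal surface of $\bS$ which, in normal coordinates, is a graph over a disc with slope below a small geometric constant. Distances below are measured before rescaling.

\begin{lemma}\label{l:model}
Let $U$ be a cluster over $M$ at scale $r$, and let $\eta\le\delta\ll r$. Suppose that near each point of $M$ the set $U\cap\bS$ lies within $O(\delta)$ of a sheet. Then over each compact set $U$ lies within $O(\delta)$ of the cone over a surface $M'\subset\bS$, called a \emph{model}. After rescaling, $M'$ converges to $M$ and has mean curvature $O(\delta/r)$ in every $C^l$. If $M$ is flat, $M'$ can be taken minimal. If $\delta\gg\eta$, the limit $w$ of Lemma \ref{l:blow} is the invariant extension of a field on $M$.
\end{lemma}

Here ``invariant'' means independent of the factor $\R$, or $1$-homogeneous. The proof also applies to clusters defined only on a bounded radial interval.

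\begin{proof}
Let $h$ be the distance to the cone over one of the sheets. Apply \eqref{e:flux} to $\phi=\chi^2h^2/|x|^2$, where $\chi$ is an angular cutoff, so that $|\nabla\phi|\lesssim\sqrt\phi$. Let $I$ be the integral of $\phi$ over $\{||x|-1|<Cr\}$. By \eqref{e:noise} and \eqref{e:nu}, $I\lesssim\delta^2r^3+\eta r^{3/2}\sqrt I$, and so $I\lesssim\delta^2r^3$.

The Hessian of $h^2/2$ has the eigenvalues $1$ and $-a_i/(1-a_i)$, where the $a_i$ are the eigenvalues of $A\cdot\bn$. As $\sum a_i=0$, its trace on any $3$-plane is at least $-Ch^2/r^2$ (cf.\ \cite{BDF}). The mean value inequality on stationary varifolds gives $h\lesssim\delta$.

Overlapping sheets are $O(\delta)$-close, with all rescaled derivatives by elliptic estimates. A partition of unity glues them to $M'$. If $M$ is flat, the linearized Dirichlet problem is invertible, so $M'$ can be corrected to a minimal surface. Finally, on the graph of $f$ over a cone we have $|x^\perp|\sim|f-\nabla^\perp_xf|$. So invariance follows from \eqref{e:noise} and Lemma \ref{l:blow}(b).
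\end{proof}

Let $\delta\gg\eta$ in Lemma \ref{l:model}, and compute $d_l$ with $U$ in place of $T$. Each $y\in U\cap\bS$ converges to a point $(x,\xi)$ of the graph of $w$, of some multiplicity $m$. By Lemma \ref{l:blow}(c), the blow-up of $U$ at $y$ at scale $\delta$ is the sum of the parallel planes through the points $w_i(x)-\xi$. Therefore
\begin{equation}\label{e:dk}
\begin{gathered}
d_m(y)\ll\delta,\qquad c\operatorname{diam}w(x)\le\lim d_k(y)/\delta\le C\operatorname{diam}w(x),\\
\lim d_l(y)/\delta\ge\min_{w_i(x)\ne\xi}|w_i(x)-\xi|\qquad\text{for }m<l\le k .
\end{gathered}
\end{equation}

\begin{lemma}\label{l:flat}
Let $y\in Z$ and $\eta\le\delta\ll r\ll1$. Let $V\ni y$ be a piece in $\bB_r(y)$ with $\Theta_V(y,r)\le k+o(1)$, and let $W$ be the component of $y$. Suppose that $\Theta_V(y',\delta)\ge k-\frac12$ for all $y'\in W\cap\bS\cap\bB_{r-\delta}(y)$. Then in $\bB_{r/2}(y)$ the piece $V$ lies within $O(\delta)$ of the cone over a sheet.
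\end{lemma}

By the diagonal principle, a small constant may replace $o(1)$ and the two signs $\ll$.

\begin{proof}
The blow-up of $V$ at scale $r$ has mass ratio at most $k$. It has density at least $k$ on the limit of $W$, which is a nonzero cycle. So it is a plane of multiplicity $k$. By monotonicity the same holds at each $y'\in W\cap\bS\cap\bB_{3r/4}(y)$ and each scale $\delta\ll s\le r/8$.

Let $b(y',s)\le s$ be the infimum of the $b$ such that $V\cap\bS\cap\bB_s(y')$ lies within $b$ of a sheet of radius $2s$. Put $s(y')=(\frac34r-|y'-y|)/100$. Choose $y'$ which maximizes $s(y')\,b(y',s(y'))$ up to a factor $2$, and call the two factors $s$ and $b$. If $sb\lesssim r\delta$, we conclude by Lemma \ref{l:model}.

Otherwise $s\ge b\gg\delta$. By the first paragraph $b\ll s$. Moreover $b(y'',s/2)\le4b$ for $y''\in W\cap\bS\cap\bB_{50s}(y')$. So Lemma \ref{l:model} applies at scale $s$, with $b$ in place of $\delta$ and with a minimal model. Since $\delta\ll b$, \eqref{e:dk} shows that the limit is $k$ times a single-valued field, which is harmonic. Perturbing the boundary values of the model by $b$ times this field gives a sheet at distance $o(b)$. This contradicts the definition of $b$.
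\end{proof}

\begin{definition}
A cluster $U$ of degree $k$ is \emph{tame}, of \emph{size} $\delta$, if $\delta=d_k(y_0)$ for some $y_0\in U\cap\bS$ and $d_k(y)\lesssim\delta$ for all $y\in U\cap\bS$. It is \emph{thin} if moreover $\delta\sim\eta$.
\end{definition}

By Lemma \ref{l:flat} on small balls, a tame cluster satisfies the hypothesis of Lemma \ref{l:model}. The same lemma shows that it suffices to check $d_k\lesssim\delta$ on one component over each small disc of $M$.

If $U$ is tame and not thin, then $\mathring w$ does not depend on the models and is defined on all of $M$. We call it the \emph{profile} of $U$. It is nonzero by \eqref{e:dk}, so tame clusters of degree one are thin. If $M$ is flat, the profile is $\Dir$-minimizing on each compact subset of $M$.

A point of the graph of a profile is \emph{regular} if the multiplicity is constant near it, and \emph{singular} otherwise. Stuvard \cite{St} proved that, outside a closed set of codimension two, a $\Jac$-minimizer is locally a sum of smooth fields which are disjoint or identical. So if all its values coincide on an open set, they coincide everywhere. Applied to the local branches of a profile, this gives:
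\begin{equation}\label{e:UC}
\text{regular points near a singular point of multiplicity $m$ have multiplicity $<m$.}
\end{equation}
The same holds for $T_\infty$, with density as multiplicity. Otherwise a regular component of multiplicity $m$ would account for all the density, and Allard's theorem would apply.

\subsection{A Liouville theorem}
Put $\mathcal R=\frac1{Q!}\mathbb Z$.

\begin{lemma}\label{l:liou}
There is a constant $0<\eps_0\le1/(4\,Q!)$ with the following property. Let $w\not\equiv0$ be an average-free $k$-valued function of $(t,\theta)\in\R\times(\R/2\pi d\mathbb Z)$, with $kd\le Q$, which is $\Dir$-minimizing on compact sets. Suppose that $|w|\le C(e^{\beta t}+e^{\beta't})$, with $0\le\beta'-\beta\le\eps_0$. Then $w=e^{\alpha t}w_0(\theta)$ for some $\alpha\in[\beta,\beta']\cap\mathcal R$, and $w$ has no singular points. If $\alpha=0$, then $w$ is constant.
\end{lemma}

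\begin{proof}
Suppose that $0\notin[\beta,\beta']$, say $\beta>0$. In the variable $e^{(t+i\theta)/d}$, $w$ extends to a $\Dir$-minimizer on $\mathbb C$. Its frequency is monotone, and its limits at $0$ and $\infty$ lie in $[d\beta,d\beta']$. They are degrees of homogeneous minimizers. By \cite[Proposition 5.1]{DS1} such degrees are fractions with denominator at most $k$, and such minimizers are regular off the origin. So the two limits agree and $w$ is homogeneous.

Suppose that $0\in[\beta,\beta']$ and that $w$ is not constant. Let $D(t)$ be the energy between $-t$ and $t$, and let $G(t)=\int|w(t,\cdot)|^2+|w(-t,\cdot)|^2$. The outer variation gives $G'=2D$. Hence $G\to\infty$ and $G'^2\le2GG''$. So $\sqrt G$ is convex, and $D\ge0.9\,G/t$ for large $t$.

Let $a^\pm$ be average-free means of $w(\pm t,\cdot)$. Averaging over all matchings shows that their squared distance is at most $|a^+|^2+|a^-|^2$. Join $w(\pm t,\cdot)$ to $a^\pm$ in unit collars, and join $a^-$ to $a^+$ linearly. Minimality and the Poincar\'e inequality give $D\le0.6\,G/t+CD'$ for large $t$. So $D\le CD'$, with $C=C(Q,n)$. For small $\eps_0$ this contradicts the growth bound.
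\end{proof}

\section{Decomposition into thin clusters}\label{s:dec}

\subsection{Zones, necks and chains}
Let $P\subset\bS$ be a nonempty set of bounded cardinality, and let $\rho=\dist(\cdot,P)$. Points $y,y'\in\bS$ with $\rho\gg\eta$ lie in the same \emph{zone} if $|y-y'|\lesssim\rho(y)\sim\rho(y')$. Blown up at scale $\rho$, a zone becomes $\bE$ minus a finite set.

Each zone has a hierarchy of clusters. Each component of the regular set of $T_\infty$ carries a cluster. If a cluster is tame and not thin, each component of the regular set of the graph of its profile carries a cluster of smaller degree, by Lemma \ref{l:blow}(c). From now on ``cluster'' means one of these. Below the size of its parent (or the scale of the zone), such a cluster agrees with $T$ near each of its points. So for $l$ up to its degree, $d_l$ may be computed with either current.

A \emph{neck} in $\bS$ is a region $\{e^a\le|y-p|\le e^b\}$ on which $\rho\sim|y-p|$. Here $p\in P$, and $a,b$ are integers with $b-a\gg1$ and $e^a\ge\eta$. Group the points of $P$ by the orders of magnitude of their distances. This gives finitely many necks and finitely many zones, called \emph{bodies}, with two properties.
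\begin{itemize}
\item Each end of a neck lies in a body or is \emph{terminal}, that is, has $\rho\sim\eta$.
\item Outside the necks, $\bS$ consists of compact parts of the bodies and of a set where $\rho\lesssim\eta$.
\end{itemize}
The \emph{depth} of $i\in[a,b]$, and of a point with $|y-p|=e^i$, is $\min\{i-a,b-i\}$. Points outside the necks have depth $0$. \emph{Deep} means of depth $\gg1$.

We may shorten a neck by a constant. By the diagonal principle, a condition which can be checked for each $j$ and holds at all deep indices then holds on the whole neck. We may also cut a neck at a deep index, which creates a new body. We first cut wherever the monotone function $\Theta(p,e^i)$ crosses a half-integer. In each deep zone $T_\infty$ is then a cone with vertex $p$, and so a sum of planes.

For integers $i\in[a,b]$ let
\[
\bA_i=\big\{x:\ e^{i-1}<\big|\tfrac x{|x|}-p\big|<e^{i+1},\ \ ||x|-1|<e^i\big\}.
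\]
For deep $i$, a component of $T$ in $\bA_i$ converges to a sum of planes. Their total multiplicity is its \emph{weight}. This is the integer nearest to its normalized mass in a compact core of $\bA_i$, which defines it for all $i$. Components which meet the core have positive weight. Each component in $\bA_i\cup\bA_{i+1}$ contains the same total weight at the two levels.

So, after shortening the neck, there are at most $Q$ sequences $(W_i)_{a\le i\le b}$ of components, called \emph{chains}, such that $W_i$ and $W_{i+1}$ lie in one component in $\bA_i\cup\bA_{i+1}$, and each component occurs as often as its weight. For each chain put
\[
f_k(i)=\sup_{W_i\cap\bS}\min\{d_k,e^i\}\ \ge\eta .
\]

\subsection{Singular pairs}
Let $\mathcal S^k_N$ be the set of pairs $(y,r)$, with $y\in Z$ and $r\le\frac14$, such that the component of $y$ in $\bB_{r/N}(y)$ contains a point $y'\in Z$ with
\[
\min\{d_k(y'),r\}\ge Nd_k(y).
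\]
A pair is \emph{$k$-singular} if it lies in $\mathcal S^k_N$ for every fixed $N$. This does not change if $r$ is multiplied by a small constant. We say that $P$ \emph{captures order $k$} if $\rho(y)\ll r$ for each $k$-singular pair. For $k>Q$ there are no such pairs.

\begin{lemma}\label{l:tame}
Suppose that $P$ captures all orders $>q$. After finitely many cuts, the following holds for each $k\ge q$.
\begin{itemize}
\item[(i)] In every zone, each cluster of degree $k$ is tame and is a piece of $T$ over the whole zone.
\item[(ii)] Each chain has an exponent $\alpha_k\in\mathcal R$ such that, along its whole neck,
\[
e^{(\alpha_k-\eps_0)l}\lesssim f_k(i+l)/f_k(i)\lesssim e^{(\alpha_k+\eps_0)l}\qquad(l\ge0).
\]
\item[(iii)] In a deep zone, a cluster of degree $k$ which contains the chain is thin, or has a profile as in Lemma \ref{l:liou} with $\alpha=\alpha_k$.
\end{itemize}
Moreover, in every zone the singular points of $T_\infty$ and of the profiles have multiplicity at most $q$.
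\end{lemma}

\begin{proof}
Let $y\in Z$ converge to a singular point of multiplicity $m$. Let $\delta$ be the size of the cluster concerned, or the scale of the zone. Then $d_m(y)\ll\delta$. For fixed $N$, the component of $y$ in $\bB_{\rho/N}(y)$ contains points $y'\in Z$ which converge to nearby regular points. By \eqref{e:UC} and \eqref{e:dk}, $d_m(y')\gtrsim\delta$. So $(y,\rho/8)$ is $m$-singular, and $m\le q$. This is the last assertion.

For $k>Q$, (i)--(iii) hold trivially with $\alpha_k=1$. Let $k\ge q$, and assume (i)--(iii) for all larger degrees.

\step{Step 1. The size of $f_k$.} By \eqref{e:UC}, a regular component of multiplicity $\ge q$ has no singular point in its closure. So clusters of degree $\ge k$ are pieces over the whole zone. There are finitely many in each zone, and their bases are finite covers of closed components of $T_\infty$. A chain which meets such a cluster stays in it throughout the zone.

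Given a chain and a zone which it meets, let $U$ be the smallest cluster of degree $\ge k$ which contains the chain. The limit of $W_i$ contains regular points. Hence, throughout the zone,
\begin{equation}\label{e:size}
f_k(i)\sim e^i\ \text{ if there is no such }U,\qquad f_k(i)\sim\delta\ \text{ if $U$ is tame of size }\delta .
\end{equation}

\step{Step 2. A maximum principle.} Fix $\beta\notin\mathcal R$ and put $g_\beta(i)=f_k(i)e^{-\beta i}$. We claim that no deep $i$ satisfies $g_\beta(i+l)\le2g_\beta(i)$ for all fixed $l$.

Suppose that $i$ does. Then $U$, if it exists, is tame. If $U$ is thin, we contradict $f_k\ge\eta$, since $\beta\ne0$. If $U$ is not thin and has degree $>k$, or if $U$ does not exist, then homogeneity and \eqref{e:dk} give $f_k(i+l)\ge cf_k(i)e^{\alpha l}$. Here $\alpha\in\mathcal R$ and $c$ does not depend on $l$, which is again a contradiction. In the remaining case $U$ has degree $k$ and a profile bounded by $Ce^{\beta t}$, against Lemma \ref{l:liou}.

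By the diagonal principle there is a constant $R_\beta$ such that each $i$ of depth $\ge R_\beta$ admits $|l|\le R_\beta$ with $g_\beta(i+l)>2g_\beta(i)$. Thus
\begin{equation}\label{e:MP}
\text{on any subinterval, $g_\beta$ attains its maximum only within $R_\beta$ of an endpoint.}
\end{equation}

\step{Step 3. The bodies.} Call an end of a chain \emph{good} unless it lies in a cluster of degree $k$ which is not tame. We use the following unique continuation property, which is proved in Section \ref{s:UC}.

\begin{lemma}\label{l:UC}
At a good end, say $a$, the numbers $\lim f_k(a+t)/f_k(a)$, for fixed $t\in\mathbb N$, do not decay faster than every exponential.
\end{lemma}

If $a$ is good and $\beta$ is large, then $g_{-\beta}$ exceeds its maximum over $[a,a+R_{-\beta}]$ at some bounded depth. So \eqref{e:MP} gives a constant $R$ with
\begin{equation}\label{e:good}
f_k(i')\lesssim e^{\beta(i-i')}\max_{[i-R,i]}f_k\qquad\text{whenever }i'\le i\text{ and }i-a\gg1 .
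\end{equation}
The symmetric statement holds if $b$ is good.

Suppose that some cluster of degree $k$ in a body is not tame. Fix a positive $\beta\notin\mathcal R$. For each such cluster $U$, let $\delta_U$ be the supremum of $d_k$ on its part of depth at most $R_\beta+R_{-\beta}+1$. Choose $U$ with the largest $\delta_U$.

The rest of $U\cap\bS$ is covered by finitely many chains. So one of them, starting in $U$ at the end $a$, say, has the following property. Among the values $f_k(a+t)$ with $t$ fixed, none has maximal order of magnitude, and some are $\gg\delta_U$. By the symmetric form of \eqref{e:good}, the end $b$ is not good. So it lies in a cluster $U'$ of degree $k$ which is not tame. By \eqref{e:MP}, the maximum of $g_\beta$ on $[a,b]$ is attained within $R_\beta$ of $b$. Hence $\delta_{U'}\gg\delta_U$, a contradiction.

\step{Step 4. The necks.} All ends are now good. Using \eqref{e:good} from both sides, we see that deep clusters of degree $k$ are tame. This proves (i). By \eqref{e:size} and the diagonal principle, $|\log f_k(i+1)-\log f_k(i)|\le\Lambda$ for a constant $\Lambda$.

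Choose finitely many $\beta\notin\mathcal R$, at steps at most $\eps_0$, running from below $-\Lambda$ to above $\Lambda$. By \eqref{e:MP}, the function $i\mapsto\max_{|l|\le R_\beta}g_\beta(i+l)$ is first nonincreasing and then nondecreasing. Cut or shorten the neck at a minimum point, for each $\beta$ and each chain. On each new neck and for each chain there are then consecutive values $\beta<\beta'$ with
\[
e^{\beta l}\lesssim f_k(i+l)/f_k(i)\lesssim e^{\beta'l}\qquad(l\ge0).
\]
The cases of Step 2 show that $[\beta,\beta']$ contains an element $\alpha_k$ of $\mathcal R$, which is unique. Lemma \ref{l:liou} now gives (ii) and (iii).
\end{proof}

\begin{lemma}\label{l:capture}
If $P$ captures all orders $>q$, then some $P'\supset P$ of bounded cardinality also captures order $q$.
\end{lemma}

\begin{proof}
Fix $N$. Among the balls $\bB_r(y)$ with $(y,r)\in\mathcal S^q_N$ select a maximal disjoint family, each time taking a radius at most twice the infimum of those available. The radii are at least $\eta$, so this terminates. For each $(y,r)\in\mathcal S^q_N$ there is a selected center within $3r$ of $y$.

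Suppose that the number of centers is bounded for some $N$, and add them to $P$. If $(y,r)$ is $q$-singular, then $(y,\kappa r)\in\mathcal S^q_N$ for each small constant $\kappa$. So $\dist(y,P')\ll r$, as required.

Otherwise the diagonal principle gives an unbounded number of disjoint balls, all belonging to $q$-singular pairs. A finite subset of $\R^{n+3}$ has a subset with a tenth of the diameter and a fixed fraction of the points. Iterating this, we find a point $p\in\bS$ such that the centers meet an unbounded number of dyadic annuli around $p$.

Apply Lemma \ref{l:tame} to $P\cup\{p\}$, and let $\rho$ refer to this set. All but boundedly many of our pairs have $r\le\rho(y)$. For fixed $R$, the points with $\rho\ge\eta$ and depth at most $R$ meet boundedly many dyadic annuli around $p$. So some $q$-singular pair has $y$ deep and $r\le\rho(y)$.

Let $U$ be the smallest cluster of degree $\ge q$ which contains $y$. By (iii) and \eqref{e:dk}, $d_q$ is comparable to the size of $U$ at every point of $U\cap\bS$. If there is no such $U$, then $d_q(y)\gtrsim\rho(y)$. In both cases $(y,r)$ is not $q$-singular, a contradiction.
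\end{proof}

By induction we obtain a set $P$ which captures all orders $\ge2$. Apply Lemma \ref{l:tame} with $q=1$. Points of multiplicity one are regular, so there are no singular points, and we conclude the following.

\begin{corollary}\label{c:thin}
There is $P$ for which Lemma \ref{l:tame} holds with $q=1$. In every zone, $T$ is the sum of finitely many thin clusters. Their distinct local branches are at mutual distance $\gg\eta$.
\end{corollary}

\section{Proof of Lemma \ref{l:UC}}\label{s:UC}

If the end is terminal, or lies in a thin cluster of degree $\ge k$, the claim follows from $f_k\ge\eta$. Otherwise let $\delta\sim f_k(a)$ be the size of the cluster $U$ in \eqref{e:size}, or the scale of the body if there is no such $U$. In this section $t$ denotes the depth, measured from the given end, and $\rho=|\cdot-p|$. Put
\[
s(t)=\sup\big\{\lim d_k(y)/\delta:\ y\in Z\text{ lies in the chain, at bounded depth}\ge t\big\}.
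\]
As in \eqref{e:size}, $s(t)>0$ for all $t$. Suppose that $s$ decays faster than every exponential. We derive a contradiction from a Carleman estimate.

\step{Step 1. Choice of parameters.} Let $t_m=\inf\{t:s(t)\le e^{-2^m}\}$, so that $t_m\to\infty$. Fix a large $t_*$ outside all the intervals $[t_m-m^{-2},t_m+m^{-2}]$. Let $t_l<t_*<t_{l+1}$, and put $\tau=4^l$. Constants below do not depend on $t_*$. For any given $C$ and $\Lambda$, if $t_*$ is large enough then
\begin{equation}\label{e:borel}
s(t-C\sigma)\le(\sigma e^{-t})^\Lambda\qquad\text{for }t\ge t_*,\quad1/\tau\le\sigma\le1 .
\end{equation}
Indeed, either $s(t-C\sigma)\le e^{-\sqrt\tau}$, or $e^{-2^m}<s(t-C\sigma)\le e^{-2^{m-1}}$ for some large $m\le l$. In the second case $C\sigma\ge m^{-2}$. In both cases $s(t-C\sigma)\le\sigma^{2\Lambda}$. It is also at most $e^{-2\Lambda t}$.

\step{Step 2. A center surface.} By (ii) for $k+1$, we have $f_{k+1}\ge c\,\delta e^{-Ct}$ at depth $t$. At a deep index with $f_k\ll f_{k+1}$, the chain lies in a cluster of degree $k$, by \eqref{e:size}. Its local branches are at distance $\gtrsim f_{k+1}$ from the rest of $T$.

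By the diagonal principle, each point $y$ of the chain at large bounded depth therefore lies in a piece $V$ in $\bB_{\rho/4}(y)$ whose mass ratio is close to $k$ and whose distance from the rest of $T$ is at least $c\,\delta e^{-Ct}$. Let $1/\tau\le\sigma\le c$. By \eqref{e:borel} and Lemma \ref{l:flat}, in $\bB_{\sigma\rho}(y)$ this piece lies within $C\delta s(t-C\sigma)$ of the cone over a sheet.

Measure in units of $\rho$. By \eqref{e:borel}, the sheets at scales $\sigma$ and $\sigma/2$ are $C\sigma e^{-t}$-close in $C^5$. The sheet at scale $c$ is $Ce^{-ct}$-close to a plane through $p$, because $T_\infty$ approaches its tangent cone at a power rate. Glue the sheets at scale $1/\tau$, rescale by the scale of the body, and let $j\to\infty$.

We obtain a fixed immersed surface $\mathcal M$ on which $t$ is proper. We give it the conformal metric $\rho^{-2}|dx|^2$. For some $0<c\le\frac12$, the quantities $|\nabla t|-1$ and $\nabla^2t$, the curvature of the normal bundle and the potential in $\Jac$ are all $O(e^{-ct})$.

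The pieces $V$ define an average-free $k$-valued normal field $g$ on $\mathcal M$. If $U$ exists, $g$ is the average-free part of the corresponding $k$ values of its profile. If not, we apply Lemma \ref{l:blow}(b) to the limit current at scale $\rho/\tau$. That current is invariant, so the good sets can be taken invariant. We extend its slices from the union of the good sets to a uniformly Lipschitz field, and let $g$ be the average-free part.

Let $D\subset\mathcal M$ be a ball of radius $1/\tau$ at depth $t\ge t_*$, and put $\bar s=s(t-C/\tau)$. Then:
\begin{itemize}
\item[(g1)] $\int_D|\nabla g|^2+\tau^2|g|^2\le C\bar s^2$.
\item[(g2)] Consider the variations $g\mapsto(1+\eps\psi)g$, and the flows of vector fields $X$ lifted by parallel transport, with support in $D$. The first variation of $\Jac$ is at most $\bar s^2(\tau e^t)^{-100}$ times the $C^2$ norm of $\psi$ or $X$.
\item[(g3)] If $D$ is centered at a point $y$ of the chain with $d_k(y)\ge c'\delta\bar s$, then $\tau^2\int_D|g|^2\ge c''\bar s^2$, where $c''>0$ depends only on $c'$.
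\end{itemize}
Property (g1) is Lemma \ref{l:blow}(a), and (g3) follows from Lemma \ref{l:blow}(c) and \eqref{e:dk}. If $U$ exists, the first variations vanish. If not, the almost minimality in Lemma \ref{l:blow}(b) gives (g2) with relative error $C(\tau e^t\bar s)^{\gamma/2}$, and we use \eqref{e:borel}.

\step{Step 3. The Carleman estimate.} Put
\[
\kappa=e^{-c(t-t_*)},\qquad\phi=\tau(t+\kappa),\qquad W=e^{2\phi},\qquad\Phi=\sup_{t\ge t_*}\kappa Ws^2<\infty .
\]
Then $\tau/2\le\phi'\le\tau$, $\phi''=c^2\tau\kappa$ and $\phi'''<0$. At $t_*+\frac12l^{-2}$ we have $s\ge e^{-2^{l+1}}$, so
\begin{equation}\label{e:Phi}
\Phi\ge W(t_*)\exp\big(4^l/(2l^2)-2^{l+2}-1\big)\ge\tau^{100}W(t_*).
\end{equation}

Let $\chi(t)$ increase from $0$ to $1$ on $[t_*,t_*+1/\tau]$. Write $m=|\nabla t|^2$ and $g_t=\nabla_{\nabla t}g$. Products of $g$ and its derivatives are summed over the $k$ values. Up to lower order terms, the two first variations are multiples of
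\[
\int2\langle\nabla_ig,\nabla_jg\rangle\nabla_iX_j-|\nabla g|^2\operatorname{div}X\qquad\text{and}\qquad\int\psi|\nabla g|^2+\langle g,\nabla_{\nabla\psi}g\rangle .
\]
Take $X=\frac12\chi W\nabla t$ and $\psi=\chi\phi'mW$, and add. The terms $\phi'm|\nabla g|^2$ cancel, and
\[
\Big|\int\chi W\big(2\phi'|g_t|^2+(2\phi'^2+\phi'')m\langle g,g_t\rangle\big)\Big|\le\mathcal E:=C\int\chi e^{-ct}W\big(|\nabla g|^2+\tau^2|g|^2\big)+\frac\Phi\tau .
\]
The term $\Phi/\tau$ accounts for the errors in (g2) and, by (g1) and \eqref{e:Phi}, for the derivatives of $\chi$. Complete the square, and integrate the remaining multiple of $\langle g,g_t\rangle$ by parts. This gives
\[
\int\chi W\Big(2\phi'|g_t+m\phi'g|^2+m^2\big(\phi'\phi''-\tfrac12\phi'''\big)|g|^2\Big)\le C\mathcal E .
\]
The left side is at least a constant times $I:=\tau^2\int\chi\kappa W|g|^2$. The choice $\psi=\chi\kappa W$ gives $\int\chi\kappa W|\nabla g|^2\le CI+\Phi/\tau$. Since $e^{-ct}=e^{-ct_*}\kappa$, we obtain $I\le C\Phi/\tau$ for large $t_*$.

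On the other hand $\kappa W$ is increasing, so some point $y$ of the chain satisfies $\kappa W\lim(d_k(y)/\delta)^2\ge\Phi/2$. By \eqref{e:Phi} its depth exceeds $t_*+C/\tau$. By the definition of $\Phi$, (g3) applies at $y$ and gives $I\ge c\,\Phi$. For large $t_*$ this is a contradiction.\qed

\section{Proof of Proposition \ref{p:surface}}\label{s:surface}

Take $P$ from Corollary \ref{c:thin}. We parametrize $Q!$ copies of the slice.

\step{Step 1. Winding numbers.} Fix a chain. At a deep index it lies in a thin cluster, whose base covers a punctured plane $d$ times. We claim that $d$ does not depend on the index.

We have $\alpha_1=0$ and $\alpha_{Q+1}=1$. Let $k$ be maximal with $\alpha_1=\dots=\alpha_k=0$. Since $f_k\le f_{k+1}$, Lemma \ref{l:tame}(ii) gives $f_k\ll f_{k+1}$ at all deep indices. So the chain lies in a cluster of degree $k$. By (iii), this cluster and its descendants along the chain are thin or have constant profiles. Hence they all have the same $d$. Therefore $kd$ is the total weight of the components within $(f_kf_{k+1})^{1/2}$ of $W_i$. This integer is defined for every $i$ and $j$, and it agrees at $i$ and $i+1$ when $i$ is deep. So it is constant on the shortened neck.

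\step{Step 2. The surface.} For deep $i$, Lemma \ref{l:model} gives a connected minimal annulus $M_i\subset\bS$ with two properties. It is a $d$-valued graph of small slope over a planar annulus. In a core of $\bA_i$ which overlaps the next core, $M_i$ and $W_i\cap\bS$ are within $O(\eta)$ of each other. By the diagonal principle such annuli exist along the whole shortened neck, with uniform constants.

Distinct branches are at distance $\gg\eta$. So any such $M_i$ is a normal graph of size $O(\eta)$ over a covering of the model of the thin cluster containing $W_i$. For deep $i$ this covering has one sheet, by Step 1. Hence, on the shortened neck, consecutive annuli are $O(\eta)$ graphs over each other. Glue them to one long annulus, and take $Q!/d$ copies of it.

Now take a thin cluster of degree $k$ in a body, and a model $M'$ of it which reaches into the adjacent necks. An end of $M'$ which winds $d'$ times has total weight $kd'$, and so contains $kd'$ chains. The copies belonging to each chain cover this end $Q!/d'$ times. So each end of $M'$ is covered $Q!\,k$ times in all. These coverings extend to a branched covering of $M'$ of degree $Q!\,k$. Indeed, one branch value suffices, whose monodromy is the inverse of the product of the boundary monodromies. Glue the annuli to this covering with a cutoff.

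Give the resulting surface the induced conformal structure. At each terminal end attach a disc, and cut the map off to the constant $p$. We obtain a closed Riemann surface $\Sigma$ and a map $u:\Sigma\to\bS$.

Consider the conformal metric $\rho^{-2}|du|^2$, smoothed, and modified near the branch points and on the discs. It converges smoothly on the bodies and on the discs. At deep points it converges to a flat cylinder of circumference $2\pi d$. So $\Sigma$ converges to a nodal curve, and we may write $\Sigma=\Sigma_{b,\lambda}$. The two metrics on $\Sigma$ are comparable with all derivatives. On the bodies this follows from convergence. At deep points it holds because the identification converges to a conformal automorphism of a cylinder.

Along each annulus $\rho$ decreases exponentially and $\rho\gtrsim\eta$. Also $|\nabla^lu|\lesssim\rho$, and $u$ is locally $O(\eta)$-close to a sheet with all derivatives. It is weakly conformal except in the terminal cutoffs, where $|\nabla^lu|\lesssim\eta$. This gives (C1)--(C3).

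\step{Step 3. The energy.} Let $\mu=\nu-\frac1{Q!}u_\sharp({\rm area})$. Since $E(u)$ equals the area up to $O(\eta^2)$, it suffices to show that $|\mu(\bS)|\lesssim\eta^2\log(1/\eta)$. Norms of test functions are taken in units of $\rho$.

In a small ball of a zone, $\mu$ splits as $\sum_l\mu_l$ according to the local branches of the thin clusters. Each $\mu_l$ has variation $O(\rho^2)$ and lies within $O(\eta)$ of a sheet, with projection $\bp_l$. We claim that
\begin{equation}\label{e:second}
|\mu_l(\phi\circ\bp_l)|\lesssim\eta^2\|\phi\|_{C^1}\qquad\text{for compactly supported }\phi .
\end{equation}
Indeed, both parts of $\mu_l(\phi\circ\bp_l)$ equal $k\int\phi+O(\eta^2)$, where $k$ is the degree. For $u$ this follows from the minimality of the sheet. For a smooth average of $\nu_t$ over $|t-1|<c\rho$ it follows from \eqref{e:mass}, Lemma \ref{l:blow}(a) and \eqref{e:noise}. To pass from this average to $\nu$, use \eqref{e:flux}. The gradient of $\phi\circ\bp_l$ is parallel to the sheet, so $|\nabla(\phi\circ\bp_l)\cdot x^\perp|\lesssim\rho^{-1}|\vec T-\vec\cN||x^\perp|$, which has integral $O(\eta^2)$.

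Put $\mathbf m=\sum_l(x-\bp_lx)\mu_l$. Taylor expansion and \eqref{e:second} give
\begin{equation}\label{e:taylor}
|\mu_l(\chi)|\lesssim\eta\rho\|\chi\|_{C^1},\qquad\mu(\chi)=\mathbf m(\nabla\chi)+O(\eta^2\|\chi\|_{C^2}).
\end{equation}

By the diagonal principle there is a constant $K$ such that each ball of radius $\rho/K$ with $\rho\ge K\eta$ admits a splitting of $T$ and $u$ into pieces with these properties and uniform constants. Any such splitting refines the one by thin clusters, and its sheets are $O(\eta)$-close to theirs. By the first estimate in \eqref{e:taylor}, two such splittings give values of $\mathbf m(Y)$ which differ by $O(\eta^2\rho\|Y\|_{C^1})$.

Take a partition of unity $\chi_a$ subordinate to these balls, with associated $\mathbf m_a$, together with one function supported in $\{\rho\lesssim\eta\}$. It has $O(\log(1/\eta))$ terms. By \eqref{e:nu}, all terms involving the last function are $O(\eta^2)$. So, up to $O(\eta^2\log(1/\eta))$,
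\[
\mu(\bS)=\sum_{a,a'}\mathbf m_a(\chi_{a'}\nabla\chi_a)=\sum_{a'}\mathbf m_{a'}\Big(\chi_{a'}\nabla\sum_a\chi_a\Big)=0 .
\]

\step{Step 4. Proof of (C4).} Since $\cT\perp u$, we have $\cT\cdot Y=\cT\cdot(Y\otimes u-u\otimes Y)u$. So it suffices to fix a skew matrix $\Omega$, put $\mathfrak f(\phi)=\int\phi(u)\,\cT\cdot\Omega u$, and show that $|\mathfrak f(\phi)|\lesssim\eta$ when $\|\phi\|_{C^{1/2}}\le1$. Integration by parts gives $\mathfrak f(1)=0$. By (C3), $\mathfrak f$ has variation $O(\eta)$ on $\{\rho\le\eta\}$ and on each set $\{r\le\rho\le2r\}$.

Let $\chi$ be a cutoff at scale $r$ around a point of $P$, with $\rho\sim r$ on $\spt\nabla\chi$. We claim that $|\mathfrak f(\chi)|\lesssim\eta$. This is clear if $r\lesssim\eta$. Otherwise $-\mathfrak f(\chi)$ is the integral of $\nabla^\top\chi\cdot\Omega x$ over the surface $u$. Up to $O(\eta)$, this is $Q!$ times the same integral over the models, counted with their degrees.

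Test the stationarity of $T$ with $\psi(|x|)\chi(x/|x|)\Omega x$, where $\psi$ is a bump of integral one and width $cr$. Since $x\cdot\Omega x=0$, the term with $\psi'$ is bounded by $Cr^{-2}\int|x^\perp|\lesssim\eta$. By Lemma \ref{l:blow}(a), the other term is a multiple $\sim1$ of the integral over the models, up to $O(\eta)$. This proves the claim.

List $P$ as $p_1,p_2,\dots$. For $i\ge2$ choose such a cutoff $\chi_i$ around $p_i$, at a scale $r_i\sim\dist(p_i,\{p_1,\dots,p_{i-1}\})$, which vanishes at the earlier points. Successively we find $c_i=O(r_i^{1/2})$ such that $\phi'=\phi-\phi(p_1)-\sum c_i\chi_i$ vanishes on $P$ and has bounded $C^{1/2}$ norm. Then $|\phi'|\lesssim\rho^{1/2}$, and summing over dyadic scales gives $|\mathfrak f(\phi')|\lesssim\eta$.\qed

\section{Proof of Proposition \ref{p:maps}}\label{s:maps}

\subsection{Harmonic necks}
For a neck with parameter $\lambda$ put
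\[
\mu=\lambda\log|\lambda|,\qquad\ell=1/\log|\lambda|,\qquad\text{so that }\lambda=\mu\ell .
\]
We treat $(\mu,\ell)\in\mathbb C\times\R$ as independent variables, and call a pair \emph{admissible} if it comes from a small $\lambda\ne0$.

\begin{lemma}\label{l:neck}
Let $f\in H^{5/2}(S^1\sqcup S^1,\bS)$ range over a small neighborhood of a constant, and let $(\mu,\ell)$ range over a small neighborhood of $0$. There are a map $\mathcal U\in C^1([0,1]\times\overline{\mathbb D}{}^2,\bS)$, close to that constant, and a matrix $\sigma$, both analytic in $(f,\mu,\ell)$, with the following properties.
\begin{itemize}
\item[(a)] For admissible $(\mu,\ell)$, the map $\mathcal U(\ell\log|z_1|,z_1,z_2)$ is harmonic on the neck, with boundary values $f$.
\item[(b)] Its energy, and its normal derivative in $H^{3/2}$, extend analytically to all $(f,\mu,\ell)$. At $\mu=\ell=0$ the normal derivative is that of the two small harmonic discs bounded by $f$.
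\item[(c)] $\mathcal U(t,0,0)$ does not depend on $t$ when $\sigma=\mu=0$. For admissible $(\mu,\ell)$, we have $|\sigma|\le C(|\lambda|^{1/3}+\omega)$, where $\omega$ is the oscillation of the harmonic map on the middle third of the neck.
\end{itemize}
Moreover $\mathcal U$ is analytic in $t$, and in $z_i$ where $|z_i|<1$.
\end{lemma}

\begin{proof}
The map $y\mapsto I-2y\otimes y$ is a local homothety from $\bS$ into $U(n+3)$. Its image is locally the fixed set of the isometries $g\mapsto\bar g$ and $g\mapsto g^{-1}$. Harmonic maps into a small ball are determined by their boundary values \cite{JK}. So it suffices to solve the Dirichlet problem in $U(n+3)$, and to compose $\mathcal U$ with an analytic retraction.

By a loop we mean an absolutely convergent Fourier series in $\zeta\in S^1$ with matrix coefficients. By the inverse function theorem, a loop near $I$ factors as $\Phi=FB$, where $F$ is unitary and $B$ has no negative powers. Put $G(\Phi)=F(-1)F(1)^{-1}$. This map is analytic, also when the coefficients lie in one of the Banach algebras $H^{3/2}$, $H^{5/2}$ or $C^1$. Its differential at $I$ is $Y\mapsto-2(Y_{-1}-Y_{-1}^*)$.

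We recall the construction of \cite{DPW}. Suppose that $\Phi$ depends holomorphically on $z$ and that $\Phi^{-1}d\Phi$ has no power of $\zeta$ below $-1$. Then the same is true of $F^{-1}dF$. So $F^{-1}dF=\zeta^{-1}\alpha+\alpha_0-\zeta\alpha^*$, with $\alpha$ of type $(1,0)$. Thus $FF(1)^{-1}$ is an extended solution in the sense of \cite{Uh}, and $G(\Phi)$ is harmonic.

Let $\mathcal O^s$ be the space of sums $a_1(z_1)+a_2(z_2)$ of holomorphic matrix functions on $\mathbb D$ which vanish at $0$ and have boundary values in $H^s$. On $z_1z_2=\lambda$, a product of two such sums is again such a sum plus a constant divisible by $\lambda$. Both parts are analytic in $\lambda$. The operator $D=z_1\partial_{z_1}-z_2\partial_{z_2}$ is an isomorphism from $\mathcal O^{5/2}$ to $\mathcal O^{3/2}$. For a loop $Y$, let $\Pi Y$ be the unique hermitian loop which has the same coefficients of order $\le-2$, has a hermitian coefficient of order $-1$, and vanishes at $\zeta=\pm1$. The map $\Pi$ is bounded and real linear.

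Take small $a\in\mathcal O^{3/2}$ and $\sigma\in\mathfrak u(n+3)$, and set $\lambda=\mu\ell$. For a loop $\xi$ with coefficients in $\mathcal O^{5/2}$, let $\lambda m$ be the constant term of $\xi a$, and put
\[
S=(\zeta^{-1}-\zeta)\sigma+\Pi(\zeta^{-1}\mu m),\qquad R=\ell S,\qquad\Xi=\zeta^{-1}a+R-\zeta^{-1}\lambda m .
\]
Then $\Xi$ has no power of $\zeta$ below $-1$. The right side of the equation
\[
D\xi=(I+\xi)\Xi-R(I+\xi)
\]
has no constant term. So the implicit function theorem gives a solution $\xi$, analytic in $(a,\sigma,\mu,\ell)$.

For admissible parameters, $\Phi=z_1^R(I+\xi)$ satisfies $\Phi^{-1}d\Phi=\Xi\,dz_1/z_1$. The loop $e^{iR\arg z_1}$ is unitary and equals $I$ at $\zeta=\pm1$, so it does not affect $G(\Phi)$. For $g_0\in U(n+3)$ put
\[
\mathcal U(t,z_1,z_2)=g_0\,G\big(e^{tS}(I+\xi(z_1,z_2))\big).
\]
With $t=\ell\log|z_1|$ this is a single-valued harmonic map. The boundary circles correspond to $t=0$ and $t=1$. So the boundary values are analytic in $(g_0,a,\sigma,\mu,\ell)$. The normal derivatives $\pm g_0\,dG(\Phi)[\Phi\Xi]$ are analytic too. At $\mu=\ell=0$ we have $R=0$, and the equation splits into the equations for two discs.

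Write $D^{-1}a=b_1+b_2$. At the origin, the linearization of the boundary values in $(g_0,a,\sigma)$ is
\[
\big(\dot g_0-2(b_1-b_1^*),\ \ \dot g_0-2(b_2-b_2^*)-4\sigma\big),
\]
after left translation. This is an isomorphism. So $(g_0,a,\sigma)$ is an analytic function of $(f,\mu,\ell)$. The energy is obtained by integrating the normal derivative along a path of boundary values, so it is analytic. Finally (c) follows from $S=(\zeta^{-1}-\zeta)\sigma+O(|\mu|)$.
\end{proof}

\subsection{Conclusion}\

\step{Step 1. Reduction to finite dimensions.} By (C2) and (C3), $u$ converges to a harmonic map $u_0$ on the surface obtained by closing $\Sigma_0$ with discs. Move $\partial\Sigma_0$ into the necks by a large constant. By (C2), Lemma \ref{l:neck} then applies to the boundary values of $u$, and $|du|\le\eps(|z_1|+|z_2|)^c$ on the necks, with $\eps$ as small as we wish.

Let $\phi_i$ be a basis of the Jacobi fields of $u_0$, restricted to $\Sigma_0$ and extended by zero. For small $x=(y,b,(\mu_e,\ell_e)_e)$ we look for $u_x\in H^3(\Sigma_0,\bS)$ and numbers $\kappa_i$ such that:
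\begin{itemize}
\item the tension of $u_x$ is the tangential part of $\sum\kappa_i\phi_i$;
\item $\int(u_x-u_0)\cdot\phi_i=y_i$;
\item the normal derivative of $u_x$ matches the one which Lemma \ref{l:neck}(b) assigns to its boundary values.
\end{itemize}
The linearization at $(u_0,0)$ and $x=0$ is an elliptic boundary value problem of index zero. It is injective. Indeed, extend an element of the kernel to the discs as a Jacobi field. Pairing with the Jacobi fields of $u_0$ gives $\kappa=0$, and then the second condition shows that the element vanishes.

So $u_x$ and $\kappa$ exist and are analytic in $x$. For admissible $x$, extend $u_x$ to $\Sigma_{b,\lambda}$ by the harmonic necks, and put $V(x)=E(u_x)$. The function $V$, the matrices $\sigma_e$ and the points $p_e=\mathcal U_e(0,0,0)$ are analytic in $x$.

\step{Step 2. Comparison with $u$.} From now on $x$ is the parameter given by the domain of $u$ and by $y_i=\int(u-u_0)\cdot\phi_i$. Put $\eta'=\eta^{9/10}$.

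Let $v$ be the difference between $u$ and the harmonic neck with the same boundary values. The gradients of both maps are at most $\omega:=C\eps/(1+\dist(\cdot,\partial\Sigma_0))$. Hence $|\Delta v|\le C\eta+\omega^2|v|+2\omega|\nabla v|$. Multiply by $v$, and use Hardy's inequality and (C1). With elliptic estimates this gives $v=O(\eta')$ in $C^1$, and in $H^3$ near the boundary. So $u|_{\Sigma_0}$ solves the system of Step 1, with $\kappa=0$, up to $O(\eta')$. Therefore, now writing $v=u-u_x$,
\begin{equation}\label{e:close}
\|v\|_{C^1(\Sigma_{b,\lambda})}+|\kappa|\lesssim\eta' .
\end{equation}
By (C1), (C2) and Lemma \ref{l:neck}(c), there is a small constant $c_1>0$ with
\begin{equation}\label{e:short}
|\sigma_e|\le|\lambda_e|^{2c_1},\qquad\eta^{1/2}\le|\lambda_e|^{2c_1}.
\end{equation}

Let $\cD(f,g)=\int df\cdot dg$, and let $\Lambda$ be $|du_x|^2+\sum\kappa_i\phi_i\cdot u_x$ times the area form. Since $v$ is orthogonal to the $\phi_i$, the equation for $u_x$ gives
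\begin{equation}\label{e:weak}
\cD(u_x,v)=\int\Lambda\,u_x\cdot v .
\end{equation}
As $u_x\cdot v=-\frac12|v|^2$, we get $E(u)-V(x)=\frac12\cD(v,v)-\frac12\int\Lambda|v|^2=O(\eta^{3/2})$.

\step{Step 3. The gradient of $V$.} Let $\mathcal X$ be the set of admissible parameters in a small closed box which satisfy $|\sigma_e|\le|\lambda_e|^{2c_1}$ for all $e$. On $\mathcal X$ consider the bounded map
\[
\Psi=\Big(x,\ \ |\lambda_e|^{c_1-1}\lambda_e,\ \ L_e\sigma_e,\ \ \frac{p_e-p_{e'}}{|p_e-p_{e'}|^{1/2}}\Big)_{e,e'},
\]
where the last entry is $0$ if $p_e=p_{e'}$. The objects $\mathcal X$, $V$ and $\Psi$ are definable in $\R_{\rm an,exp}$. By \cite{DM}, this structure is o-minimal, and each definable function of one variable is eventually bounded by an iterated exponential. For the basic properties of o-minimal structures used below, see \cite{vdD}.

Partition $\mathcal X$ into finitely many definable $C^1$ cells, on which $\Psi$ is $C^1$ and each $p_e-p_{e'}$ vanishes identically or nowhere. Our parameter $x$ lies in a fixed cell $\mathcal C$. Let a dot denote the derivative at $x$ along a curve in $\mathcal C$. We claim that
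\begin{equation}\label{e:slope}
|\dot V|\lesssim\eta\,|\dot\Psi| .
\end{equation}

Identify nearby necks by the coordinate $z_1$ on one half and $z_2$ on the other, interpolating in a middle band of unit length. The conformal structure then varies at rate $O(|\dot x|)$ on $\Sigma_0$ and $O(|\dot\lambda_e/\lambda_e|)$ on the band. Let $X=\dot u_x$, so that $\dot V=\cD(u_x,X)+\frac12\dot\cD(u_x,u_x)$. With $v$ held fixed, \eqref{e:weak} holds along the whole curve. Differentiate it, add the result, and use $u\cdot X=v\cdot X$:
\[
\dot V=-\int\cT\cdot X+\tfrac12\dot\cD(u,u)-\tfrac12\dot\cD(v,v)+\int(|du|^2-\Lambda)\,v\cdot X+\tfrac12\int\dot\Lambda|v|^2 .
\]
The second term is controlled by the Hopf differential, and the last three by \eqref{e:close}. Together they are $O\big(\eta^{3/2}(|\dot x|+\sum|\dot\lambda_e/\lambda_e|)\big)$. Since $|\lambda_e|^{c_1}|\dot\lambda_e/\lambda_e|\lesssim|\dot\Psi|$, this is $O(\eta|\dot\Psi|)$ by \eqref{e:short}.

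For the first term, the last entry of $\Psi$ gives $|\dot p_e-\dot p_{e'}|\le2|\dot\Psi||p_e-p_{e'}|^{1/2}$. So there is $Y$ with $Y(p_e)=\dot p_e$ and $\|Y\|_{C^{1/2}}\lesssim|\dot\Psi|$. On the neck $e$ put $\omega=|z_1|+|z_2|+|\lambda_e|^{2c_1}$. Lemma \ref{l:neck}(c), \eqref{e:close} and \eqref{e:short} give
\[
|u-p_e|\lesssim\omega,\qquad|X-\dot p_e|\lesssim\omega|\dot x|+|\dot\sigma_e|+|\lambda_e|^{2c_1}|\dot\lambda_e/\lambda_e| .
\]
The integral of $\omega^{1/2}$ over the neck is bounded, and $L_e|\dot\sigma_e|\lesssim|\dot\Psi|$ by the third entry of $\Psi$. Hence $\int|X-Y(u)|\lesssim|\dot\Psi|$ over all of $\Sigma_{b,\lambda}$. Now (C3) and (C4) give $|\int\cT\cdot X|\lesssim\eta|\dot\Psi|$. This proves \eqref{e:slope}.

\step{Step 4. Kurdyka's argument.} Let $V_0=V(0)=\lim V(x)$. We may assume that $V(x)\ne V_0$. Then the values of $|V-V_0|$ on $\mathcal C$ contain an interval $(0,\eps)$. At a point of $\mathcal C$, let $\mathfrak s$ be the supremum of $|\dot V|/|\dot\Psi|$ over tangent directions. Let $\vartheta(s)$ be the infimum of $\mathfrak s$ on $\{|V-V_0|=s\}$.

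By definable choice there is a definable curve $\gamma(s)$ in these level sets with $\mathfrak s(\gamma(s))\le\vartheta(s)+s$. For small $s$ it is $C^1$, and
\[
1=|(V\circ\gamma)'|\le(\vartheta(s)+s)\,|(\Psi\circ\gamma)'| .
\]
The bounded definable curve $\Psi\circ\gamma$ has a limit at $0$. By exponential boundedness, its distance from this limit is $o(\varphi_N(s))$ for some $N$. Ratios of definable functions have limits, so l'H\^opital's rule gives $|(\Psi\circ\gamma)'|=o(1/\psi_N(s))$. Since $s=o(\psi_N(s))$, it follows that $\vartheta(s)\ge\psi_N(s)$ for small $s$. With \eqref{e:slope} we conclude that $\psi_N(|V(x)-V_0|)\le\mathfrak s(x)\lesssim\eta$.\qed

\begin{thebibliography}{99}
\bibitem{AA} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).
\bibitem{Alm} F. J. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.
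\bibitem{BDF} C. Brena, C. De Lellis and F. Franceschini, \emph{$C^\infty$ rectifiability of stationary integral varifolds}, preprint, 2025.
\bibitem{Open} J. E. Brothers (ed.), \emph{Some open problems in geometric measure theory and its applications}, Proc. Sympos. Pure Math. 44 (1986).
\bibitem{Ch} S. X. Chang, \emph{Two-dimensional area minimizing integral currents are classical minimal surfaces}, J. Amer. Math. Soc. 1 (1988).
\bibitem{DMS} C. De Lellis, P. Minter and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents III}, arXiv:2304.11553.
\bibitem{DS1} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011).
\bibitem{DS2} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. 24 (2014).
\bibitem{DSS} C. De Lellis, E. Spadaro and L. Spolaor, \emph{Uniqueness of tangent cones for $2$-dimensional almost minimizing currents}, Comm. Pure Appl. Math. 70 (2017).
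\bibitem{DSS3} C. De Lellis, E. Spadaro and L. Spolaor, \emph{Regularity theory for $2$-dimensional almost minimal currents III: blowup}, J. Differential Geom. 116 (2020).
\bibitem{DPW} J. Dorfmeister, F. Pedit and H. Wu, \emph{Weierstrass type representation of harmonic maps into symmetric spaces}, Comm. Anal. Geom. 6 (1998).
\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem{DM} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).
\bibitem{EFM} N. Edelen, L. A. Franco Reyna and P. Minter, \emph{Entire area-minimizing surfaces in $\R^n$ of density two are quadratic or planar}, arXiv:2606.15795.
\bibitem{HK} J. H. Hubbard and S. Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. 98 (2014).
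\bibitem{JK} W. J\"ager and H. Kaul, \emph{Uniqueness and stability of harmonic maps and their Jacobi fields}, Manuscripta Math. 28 (1979).
\bibitem{KW} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area minimizing currents: a uniform height bound, estimates away from branch points of rapid decay, and uniqueness of tangent cones}, arXiv:2304.10272.
\bibitem{Ku} K. Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).
\bibitem{Li} Y. Li, \emph{Uniqueness of tangent cones with immersed special Legendrian links}, arXiv:2610.10790.
\bibitem{MRS} A. Malchiodi, M. Rupflin and B. Sharp, \emph{{\L}ojasiewicz inequalities near simple bubble trees}, arXiv:2007.07017.
\bibitem{Mo} F. Morgan, \emph{On the singular structure of two-dimensional area minimizing surfaces in $\R^n$}, Math. Ann. 261 (1982).
\bibitem{Ri} T. Rivi\`ere, \emph{A lower-epiperimetric inequality for area-minimizing surfaces}, Comm. Pure Appl. Math. 57 (2004).
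\bibitem{Ru} M. Rupflin, \emph{{\L}ojasiewicz inequalities for almost harmonic maps near simple bubble trees}, arXiv:2101.05527.
\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{Si1} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Si2} L. Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994).
\bibitem{St} S. Stuvard, \emph{Multiple valued Jacobi fields}, Calc. Var. Partial Differential Equations 58 (2019).
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.
\bibitem{Tr} M. Traizet, \emph{Opening nodes in the DPW method: co-planar case}, arXiv:2008.07461.
\bibitem{Uh} K. Uhlenbeck, \emph{Harmonic maps into Lie groups (classical solutions of the chiral model)}, J. Differential Geom. 30 (1989).
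\bibitem{Wh} B. White, \emph{Tangent cones to two-dimensional area-minimizing integral currents are unique}, Duke Math. J. 50 (1983).
\bibitem{Wo} S. A. Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. 31 (1990).
\end{thebibliography}

\end{document}
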